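# EMPIRICAL SPECTRAL PROCESSES ARE DOMINATED BY THE EMPIRICAL PROCESS OF AN INDEPENDENT SAMPLE

Claude

*Autonomous unpublished manuscript*

We compare the empirical spectral process of a time series with the multiplier empirical process of $n$ independent points in the frequency or time-frequency domain. For Gaussian data, the first is dominated in convex order by a constant multiple of the second, whatever the index class. A comparison of expected suprema holds for non-Gaussian and nonlinear processes.

It follows that, given more than four moments, every Donsker class is also a Donsker class for the periodogram and the local periodogram. For stationary Gaussian series we obtain a necessary and sufficient condition. Nonparametric maximum likelihood estimators, based on either Whittle's or the exact likelihood, inherit the bounds of the i.i.d. theory.

The main tool is an exact discretization of positive matrix-valued measures by independent points, without logarithmic oversampling.

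**1. Introduction.** Many statistics of a time series $X_1,\dots,X_n$ are weighted integrals of a periodogram. Sample covariances, the empirical spectral distribution function and the random part of Whittle's likelihood all have the form $\int\phi(\lambda)I_n(\lambda)\,d\lambda$. For a locally stationary process [6], a function $\phi(u,\lambda)$ of time and frequency is integrated against a local periodogram. In nonparametric problems these integrals must be controlled uniformly over a class $\Phi$. A familiar heuristic treats $I_n$ as a collection of independent exponential variables. If this could be trusted uniformly in $\phi$, classical empirical process theory would become available to spectral analysis as a whole.

The existing results fall well short of that. Let $H$ be the $L_2$-entropy of $\Phi$. For independent data, finiteness of $\int\sqrt H$, in its bracketing or uniform version, gives a functional central limit theorem. Dahlhaus [5], who introduced the function-indexed spectral process, requires $\int H^2<\infty$, and the same condition appears in [8] and [10]. Mikosch and Norvaiša [17] treat linear processes with four moments under a metric entropy condition. Bardet, Doukhan and León [3] treat Sobolev balls. For Gaussian locally stationary processes, Dahlhaus and Polonik [7] need $\int H<\infty$. Because of the missing square root, their rates for global maximum likelihood are slower than those for sieves, and they ask whether this is necessary. General bounds for Gaussian chaos ([14]; [19], Chapter 15) involve chaining in operator norm, which the classical conditions on $\Phi$ do not directly provide.

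We use no entropy condition and compare the two processes directly. Let $Z_1,\dots,Z_n$ be independent uniform points in the frequency or time-frequency domain, and let $\xi_1,\dots,\xi_n$ be independent symmetrized exponential variables. For a Gaussian series with bounded covariance matrix and for *every* class $\Phi$, we show that

$$
\mathrm E\sup_{\phi\in\Phi}\Big|\int\phi\,(I_n-\mathrm EI_n)\Big|\le C\,\mathrm E\sup_{\phi\in\Phi}\Big|\frac1n\sum_{i=1}^n\xi_i\phi(Z_i)\Big|. \tag{1}
$$

Thus any bound for the right-hand side, whether from bracketing, VC theory or contraction, is a bound for the spectral process. The comparison holds for all convex functionals and for general nonnegative quadratic statistics. A version of (1) holds for nonlinear processes with finitely many moments.

Section 2 states the comparison theorems. Section 3 applies them to nonparametric likelihood estimation. Section 4 contains the functional limit theorem, a converse, and a counterexample for the pre-periodogram. Section 5 collects the proofs, which use some comparison inequalities given in the Appendix.

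## 2. Basic ideas and the main result.

2.1. *Nonnegative quadratic statistics.* For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semidefinite. The spectral and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$.

DEFINITION 2.1 (Admissible measures). Let $\mu$ be a finite measure on a space $S$. A measure $M$ on $S$ with values in the real positive semidefinite $d\times d$ matrices is *$\mu$-admissible* if

$$
M(S)\preceq I\qquad\text{and}\qquad \operatorname{tr}M(B)\le\mu(B)\quad\text{for all measurable }B. \tag{2}
$$

We write $M(\phi)=\int\phi\,dM$. For a random vector $X$ we put

$$
Q(\phi)=X'M(\phi)X-\mathrm E\,X'M(\phi)X. \tag{3}
$$

Usually $\mu=nP$ with a probability measure $P$, and $\|\cdot\|_2$ is the norm of $L_2(P)$. We write $\|Q\|_\Phi=\sup_{\phi\in\Phi}|Q(\phi)|$ and $\Phi_\delta=\{\phi-\psi:\phi,\psi\in\Phi,\ \|\phi-\psi\|_2\le\delta\}$.

EXAMPLE 2.2 (Periodograms). (a) Let $h$ be continuous on $[0,1]$ and positive on $(0,1)$. For $1\le N\le n$, put $h_s=h(s/(N+1))$, $H_N=\sum_{s=1}^Nh_s^2$ and $L=n-N+1$. The *local periodogram* is

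$$
I_n(u,\lambda)=\frac1{2\pi H_N}\Big|\sum_{s=1}^Nh_sX_{j-1+s}e^{-i\lambda s}\Big|^2,\qquad \frac{j-1}L<u\le\frac jL,\quad j=1,\dots,L. \tag{4}
$$

For $N=n$ and $h\equiv1$ this is the ordinary periodogram. Let $P$ be uniform on $S=(0,1]\times[-\pi,\pi]$. Then $n\iint\phi I_n\,d\lambda\,du=X'M(\phi)X$ with $\operatorname{tr}M=nP$. The matrix $M(S)$ is diagonal with entries at most $n\min(1/L,\|h\|_\infty^2/H_N)$. This is bounded, since $\max(L,N)\ge n/2$. So $M$ is $nP$-admissible after division by a constant. The same is true of $A'MA$ if $\|A\|$ is bounded, which covers $X=AY$ with $Y$ standard normal.

(b) Let $X$ be stationary Gaussian with spectral density $f$ in the Muckenhoupt class $A_1$, for instance $f(\lambda)=|\lambda|^{-\alpha}$ with $0\le\alpha<1$. After whitening $X$, the statistic $n\int\phi I_n/f\,d\lambda$ is admissible up to a constant. The trace bound follows from $\mathrm EI_n\le Cf$. The norm bound is the uniform boundedness of Fourier partial sums on $L_2(1/f)$ [13]. Long memory is therefore covered as well.

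2.2. *The comparison theorem.* Let $Z_i$ be i.i.d. with law $P$. Independently, let $\xi_i$ be i.i.d. with density $e^{-|x|}/2$. The complexity of $\Phi$ in the i.i.d. theory is

$$
R_n(\Phi)=\mathrm E\Big\|\sum_{i=1}^n\xi_i\phi(Z_i)\Big\|_\Phi. \tag{5}
$$

All classes are separable subsets of $L_1(P)$, on which $Q$ is continuous. We interpret (5) as a supremum over finite subclasses, so no measurability problem arises.

THEOREM 2.3 (Comparison). *Let $M$ be $nP$-admissible and let $X$ be standard normal. For every integrable $\phi:S\to\mathbf R^k$ and every convex $\Psi:\mathbf R^k\to\mathbf R$,*

$$
\mathrm E\,\Psi\big(Q(\phi_1),\dots,Q(\phi_k)\big)\le \mathrm E\,\Psi\Big(7\sum_{i=1}^n\xi_i\phi(Z_i)\Big). \tag{6}
$$

*In particular, $\mathrm E\|Q\|_\Phi\le7R_n(\Phi)$ for every class $\Phi$.*

The idea is as follows. Suppose that $M=\sum_i\delta_{z_i}a_ia_i'$ with $\sum_ia_ia_i'\preceq I$. Then $(a_i'X)_i$ has covariance at most $I$, so it is dominated by a vector of independent normal variables. The next theorem reduces every admissible measure to this case, with *independent* points $z_i$.

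THEOREM 2.4 (Discretization). *Let $M$ be $nP$-admissible and $c_0=3.24$. On some probability space there are i.i.d. points $Z_1,\dots,Z_n$ with law $P$, a random sign $s$, and random vectors $a_1,\dots,a_n$ with $\sum_ia_ia_i'\preceq I$ almost surely, such that*

$$
M(\phi)=c_0\,\mathrm E\Big[s\sum_{i=1}^n\phi(Z_i)\,a_ia_i'\Big]\qquad\text{for all }\phi\in L_1(P). \tag{7}
$$

Theorem 2.3 also gives the spectral analog of Talagrand's inequality.

COROLLARY 2.5. *In Theorem 2.3, suppose that $|\phi|\le b$ and $\|\phi\|_2\le\sigma$ on $\Phi$. Then, with a universal constant $C$ and for all $x>0$,*

$$
\Pr\big(\|Q\|_\Phi>C\{R_n(\Phi)+\sigma\sqrt{nx}+bx\}\big)\le2e^{-x}.
$$

2.3. *Non-Gaussian and nonlinear processes.* The following condition involves no form of stationarity. Everything in it except $K$ and $q$ may depend on $n$.

ASSUMPTION 2.6. Let $q>2$. We have $(X_1,\dots,X_n)'=AY$, where $A:\ell^2(\mathbf Z)\to\mathbf R^n$ and $\|A\|\le K$. The $Y_t$ are centered functions of independent variables $(\varepsilon_s)_{s\in\mathbf Z}$, with $\|Y_t\|_q\le K$ and

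$$
\|Y_t-\mathrm E(Y_t\mid\varepsilon_{t-m},\dots,\varepsilon_{t+m})\|_q\le\psi(m),\qquad\sum_{m\ge1}m\psi(m)\le K,
$$

for a nonincreasing function $\psi$.

Taking $Y_t=\varepsilon_t$ covers the locally stationary processes of [7, 8] with i.i.d. innovations in $L_q$. Define

$$
R_{n,q}(\Phi)=\Big(\sum_{m\in\{1,2,4,\dots\},\ m\le n}(n/m)^{1/q}R_m(\Phi)^{1/2}\Big)^2. \tag{8}
$$

THEOREM 2.7. *Under Assumption 2.6, every $nP$-admissible $M$ and every class $\Phi$ satisfy*

$$
\mathrm E\|Q\|_\Phi\le C\,R_{n,q}(\Phi),
$$

*where $C$ depends only on $K$ and $q$. If $q>4$, the right-hand side is at most a constant times $\sqrt n\,\max_{m\le n}R_m(\Phi)/\sqrt m$.*

2.4. *Discussion.* Why does plain sampling not prove Theorem 2.4? One can always write $M(\phi)=\mathrm E\sum_i\phi(Z_i)v_iv_i'$ with independent pairs $(Z_i,v_i)$. However, $\|\sum_iv_iv_i'\|$ can then be of order $\log n/\log\log n$. Known ways to avoid logarithms when sampling frames use the Kadison–Singer theorem [11, 16] or sequential selection [4]. They give up the independence of the points, which (1) requires.

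We keep the points and change the vectors, multiplying each by a leave-one-out resolvent. Such resolvents are standard in random matrix theory, and are used to control bias in [9]. The point here is that the resulting bias is one fifth of another admissible measure. It can therefore be removed exactly by iteration.

Positivity of $M$ is essential. The pre-periodogram used in [7, 8] takes negative values, and Proposition 4.4 shows that (1) is false for it. Accordingly, Section 3 answers the question on global estimation for the local periodogram and for the exact likelihood. It makes no claim about the pre-periodogram estimator of [7]. We do not know the best constant in (6), or whether Theorem 4.1 holds with exactly four moments.

**3. Nonparametric maximum likelihood estimation.** In this section, estimators are assumed to exist and to be measurable.

3.1. *Whittle's likelihood.* Let $I_n$ and $P$ be as in Example 2.2(a). Let $\mathcal F$ be any class of functions with values in $[1/K,K]$, and let

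$$
\hat f_n=\operatorname*{argmin}_{g\in\mathcal F}\int\Big\{\log g+\frac{I_n}g\Big\}\,dP.
$$

Let $\mathcal F^*(f,\delta)$ consist of those functions $t(1/g-1/f)$, with $g\in\mathcal F$ and $0\le t\le1$, whose $L_2$-norm is at most $\delta$.

THEOREM 3.1. *Under Assumption 2.6, for every $f\in\mathcal F$ and $\delta>0$,*

$$
\mathrm E\|\hat f_n-f\|_2\le C\Big\{\delta+\frac{R_{n,q}(\mathcal F^*(f,\delta))}{n\delta}+\|\mathrm EI_n-f\|_2\Big\},
$$

*where $C$ depends only on $K,q,h$. If $X$ is Gaussian, $R_{n,q}$ may be replaced by $R_n$.*

The model need not be convex or correctly specified. Suppose, for example, that $\mathcal F$ has bracketing entropy $O(\epsilon^{-\gamma})$ with $0<\gamma<2$. Put $\delta_m=m^{-1/(2+\gamma)}$. Lemma 3.4.3 of [20] gives, for $m\le n$,

$$
R_m(\mathcal F^*(f,\delta_n))\le R_m(\mathcal F^*(f,\delta_m))\le Cm\delta_m^2. \tag{9}
$$

Apart from the bias (see Remark 4.2), the global estimator therefore has the i.i.d. rate $n^{-1/(2+\gamma)}$ whenever $q>2+4/\gamma$. For the squared observations this means more than $1+2/\gamma$ moments, which is the threshold found in [12] for least squares with independent errors.

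3.2. *The exact likelihood under an arbitrary design.* Let $X\sim\mathcal N(0,\Sigma(f))$ in $\mathbf R^n$, where

$$
\Sigma(g)=\Sigma_0+\int g\,dM_0.
$$

Here $\Sigma_0\succeq0$ and the positive matrix measure $M_0$ are known, and $\Sigma=\Sigma(f)$ is invertible. Examples are stationary processes and fields observed at arbitrary sites, with or without noise, and locally stationary wavelet processes [18].

Let $\hat f_n$ maximize the exact likelihood over a class $\mathcal F\ni f$ of positive functions with $1/K\le g/f\le K$. Define

$$
M(\phi)=\Sigma^{-1/2}M_0(f\phi)\Sigma^{-1/2},\qquad\Theta=\{g/f-1:g\in\mathcal F\}.
$$

Since $M(S)\preceq I$, the measure $M$ is $nP$-admissible for some probability $P$, which we fix. Let $N(\delta,\Theta)$ be the covering number in $L_2(P)$, with centers in $\Theta$.

THEOREM 3.2. *Suppose that $\log N(\delta,\Theta)\le Kn\delta^2$ and $R_n(\Theta_\delta)\le Kn\delta^2$. Then, with probability at least $1-3e^{-x}$, the Kullback–Leibler divergence satisfies*

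$$
\mathrm{KL}\big(\mathcal N(0,\Sigma(f)),\,\mathcal N(0,\Sigma(\hat f_n))\big)\le C(n\delta^2+x),
$$

*where $C$ depends only on $K$.*

For instance, let the spectral density be a known function times an unknown factor that is monotone in $|\lambda|$ and lies between two positive constants. Such factors have bracketing entropy $O(1/\epsilon)$ uniformly in $P$ ([20], Theorem 2.7.5). As in (9), we may take $\delta=n^{-1/3}$. The divergence per observation is then $O_P(n^{-2/3})$, uniformly over all choices of the observation times.

**4. The time-varying empirical spectral process.** With $I_n$ and $P$ from Example 2.2(a), let

$$
E_n(\phi)=\sqrt n\int_0^1\!\!\int_{-\pi}^\pi\phi(u,\lambda)\{I_n(u,\lambda)-\mathrm EI_n(u,\lambda)\}\,d\lambda\,du=\frac{Q(\phi)}{\sqrt n}.
$$

Its finite-dimensional limits are determined by the weighted sample covariances

$$
\frac1{\sqrt n}\sum_{t=1}^{n-k}w\Big(\frac tn\Big)(X_tX_{t+k}-\mathrm EX_tX_{t+k}),\qquad k\ge0,\quad w\text{ a polynomial}. \tag{10}
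$$

THEOREM 4.1 (Functional limit theorem). *Let Assumption 2.6 hold with $q>4$. Let $\Phi$ be any $P$-Donsker class with $\sup_\Phi|\int\phi\,dP|<\infty$.*

(i) *For every sequence of window lengths $N$,*

$$
\lim_{\delta\to0}\limsup_{n\to\infty}\mathrm E\|E_n\|_{\Phi_\delta}=0.
$$

(ii) *Suppose that the variables (10) converge jointly to centered normal variables. If $N\to\infty$ and $N/n\to0$, then $E_n$ converges weakly in $\ell^\infty(\Phi)$ to a tight Gaussian process. The same holds for the ordinary periodogram and functions of $\lambda$ alone, where only $w\equiv1$ is needed.*

The theorem covers unbounded classes, the indicators of all convex regions of the time-frequency domain, and everything obtained from the permanence properties in [20], Section 2.10.

REMARK 4.2. (i) For the locally stationary processes of [7] and [8], the hypothesis on (10) follows from [8], Theorem 2.5. The limit covariance is the one found there,

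$$
2\pi\iint\phi(u,\lambda)\{\psi(u,\lambda)+\psi(u,-\lambda)\}f^2\,d\lambda\,du+\kappa_4\int\Big(\int\phi f\,d\lambda\Big)\Big(\int\psi f\,d\lambda\Big)du,
$$

where $\kappa_4$ is the fourth cumulant of the innovations.

(ii) One may center at $f$ whenever $\|\mathrm EI_n-f\|_2=o(n^{-1/2})$. For the ordinary periodogram of a stationary series with covariances $c(k)$, Parseval's identity gives this if $\sum|k|c(k)^2<\infty$.

For local periodograms, let $c(u,k)$ be the covariances belonging to $f(u,\cdot)$. Assume that $\sum k^2\sup_u|c(u,k)|<\infty$, and that $|\operatorname{cov}(X_t,X_{t+k})-c(u,k)|\le(|t/n-u|+1/n)\beta_k$ with $\sum\beta_k<\infty$. If $h$ is Lipschitz and vanishes at $0$ and $1$, then $1-\sum_sh_sh_{s+k}/H_N=O(k^2/N^2)$. Hence $\|\mathrm EI_n-f\|_\infty=O(N/n+N^{-2})$. This gives the usual range $n^{1/4}\ll N\ll n^{1/2}$; compare [6].

The comparison can be reversed once the details of $\phi$ that a periodogram cannot resolve are removed. Let $v_d=2F_{2d}-F_d$, where $F_d$ is the Fejér kernel with coefficients $(1-|k|/d)_+$. Let $V_d\phi=(2\pi)^{-1}v_d*\phi$ be the de la Vallée Poussin mean. It preserves the Fourier coefficients with $|k|\le d$ and removes those with $|k|\ge2d$.

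THEOREM 4.3 (Two-sided comparison). *Let $X$ be stationary Gaussian with $1/K\le f\le K$, and let $I_n$ be the ordinary periodogram. For every class $\Phi$ of even, square-integrable functions of $\lambda$ and every $n\ge10$,*

$$
c\,R_n(V_{\lfloor n/10\rfloor}\Phi)\le\sqrt n\,\mathrm E\|E_n\|_\Phi\le C\,R_n(V_n\Phi), \tag{11}
$$

*where $c,C>0$ depend only on $K$. Consequently, $E_n$ converges weakly in $\ell^\infty(\Phi)$ to a tight limit if and only if $\Phi$ is totally bounded in $L_2$ and*

$$
\lim_{\delta\to0}\limsup_{n\to\infty}n^{-1/2}R_n(V_n(\Phi_\delta))=0. \tag{12}
$$

Finally, consider the pre-periodogram $J_n(t/n,\lambda)=(2\pi)^{-1}\sum X_rX_se^{-i\lambda(r-s)}$, where the sum is over $1\le r,s\le n$ with $\lfloor(r+s)/2\rfloor=t$. Put $F_n^J(\phi)=n^{-1}\sum_t\int\phi(t/n,\lambda)J_n(t/n,\lambda)\,d\lambda$.

PROPOSITION 4.4. *There is a uniformly bounded class $\Phi$ with sup-norm entropy $O(\epsilon^{-1}\log(1/\epsilon))$, hence a Donsker class, such that for Gaussian white noise $\sqrt n\,\|F_n^J-\mathrm EF_n^J\|_\Phi\to\infty$ in probability along $n=2^l$.*

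So for the pre-periodogram, no entropy condition that is weaker than $\int H<\infty$ by a power of $\epsilon$ can suffice on its own. The class does not satisfy the additional bound on $v_\Sigma$ assumed in [7].

**5. Proofs.** We refer to facts (A1)–(A3) and Lemma A.1 of the Appendix. In inequalities for expected suprema we may assume that $\Phi$ is finite. Throughout, $r_i$ are independent random signs, and $\eta_i,\tilde\eta_i$ are independent standard normal variables.

PROOF OF THEOREM 2.4. The measure $M$ has a density $m(z)\succeq0$ with respect to $nP$, and $\operatorname{tr}m(z)\le1$. Let $w_k(z)$ be the columns of $m(z)^{1/2}$. Draw $Z\sim P$. Given $Z$, let $v=w_k/|w_k|$ with probability $|w_k|^2$, and let $v=0$ with the remaining probability. Then

$$
|v|\le1,\qquad M(\phi)=n\,\mathrm E[\phi(Z)vv'].
$$

Take $n$ independent copies $(Z_i,v_i)$ and put

$$
T=\sum_iv_iv_i',\qquad W=\Big(I+\frac T5\Big)^{-1},\qquad W_i=\Big(I+\frac{T-v_iv_i'}5\Big)^{-1},\qquad G=\mathrm EW_1.
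$$

We have $\mathrm ET\preceq I$, and matrix inversion is operator convex. Hence $\frac56I\preceq G\preceq I$. Define

$$
b_i=G^{-1}W_iv_i.
$$

*The norm bound.* By the Sherman–Morrison formula, $W_iv_i=(1+v_i'W_iv_i/5)\,Wv_i$. The scalar factor is at most $6/5$. Since $t/(1+t/5)^2\le5/4$ for $t\ge0$,

$$
\sum_ib_ib_i'\preceq\Big(\frac65\Big)^2G^{-1}WTWG^{-1}\preceq\beta I,\qquad\beta=\Big(\frac65\Big)^4\frac54=2.592. \tag{13}
$$

*The bias.* Let $D=G^{-1}(W_1-G)$, so that $b_1=(I+D)v_1$. The matrix $D$ is centered and independent of $(Z_1,v_1)$. Therefore

$$
\mathrm E\sum_i\phi(Z_i)b_ib_i'=M(\phi)+\tfrac15M_1(\phi),\qquad M_1(\phi):=5\,\mathrm E[DM(\phi)D']. \tag{14}
$$

From $W_1^2\preceq W_1$ we get $\mathrm E(W_1-G)^2\preceq G-G^2\preceq\frac5{36}I$. Together with $G^{-2}\preceq\frac{36}{25}I$, this gives

$$
\mathrm EDD'\preceq\tfrac15I,\qquad\mathrm ED'D\preceq\tfrac15I.
$$

The first inequality yields $M_1(S)\preceq I$. The second yields $\operatorname{tr}M_1(B)=5\operatorname{tr}(M(B)\,\mathrm ED'D)\le\operatorname{tr}M(B)$. So $M_1$ is again $nP$-admissible.

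*Iteration.* Put $a_i=b_i/\sqrt\beta$ and $N_0(\phi)=\mathrm E\sum_i\phi(Z_i)a_ia_i'$. Then (14) reads $M=\beta N_0-M_1/5$. Applying the construction to $M_1$ gives $M_1=\beta N_1-M_2/5$, and so on. Since $\|M_k(\phi)\|\le n\int|\phi|\,dP$ for all $k$,

$$
M(\phi)=\beta\sum_{k\ge0}(-1/5)^kN_k(\phi).
$$

Now choose $k$ with probability $\frac45\,5^{-k}$, use the $k$th construction, and set $s=(-1)^k$. The $Z_i$ are i.i.d. with law $P$ for each $k$. This proves (7) with $c_0=5\beta/4=3.24$. $\square$

PROOF OF THEOREM 2.3. Let $\tilde X$ be an independent copy of $X$. By Jensen's inequality, $Q(\phi)$ is dominated in convex order by

$$
X'M(\phi)X-\tilde X'M(\phi)\tilde X=(X+\tilde X)'M(\phi)(X-\tilde X).
$$

As a process, this has the law of $2X'M(\phi)\tilde X$. Take the variables of Theorem 2.4 independent of $(X,\tilde X)$. By (7), $2X'M(\phi)\tilde X$ is a conditional expectation of

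$$
2c_0\sum_i\phi(Z_i)\,(s\,a_i'X)(a_i'\tilde X).
$$

Given $(s,Z,a)$, the vectors $(s\,a_i'X)_i$ and $(a_i'\tilde X)_i$ are independent and Gaussian. Their covariance is the Gram matrix of the $a_i$, which is at most $I$. Two applications of (A1) replace them by $(\eta_i)$ and $(\tilde\eta_i)$.

The product $\eta_i\tilde\eta_i$ has characteristic function $(1+t^2)^{-1/2}$. Adding an independent copy therefore produces $\xi_i$, and this is an increase in convex order. So is replacing the factor $2c_0$ by $7$, because the sum is centered. $\square$

PROOF OF COROLLARY 2.5. We use the uniform Hanson–Wright inequality [1]. For a bounded set of symmetric matrices $B$, the variable $\sup_B(X'BX-\operatorname{tr}B)$ exceeds its mean by more than $C(\sqrt x\,\mathrm E\sup_B|BX|+x\sup_B\|B\|)$ with probability at most $2e^{-x}$.

Take $B=\pm M(\phi)$, so that $\|B\|\le b$. By (A3), Theorem 2.3 and the contraction inequality ([15], Theorem 4.12),

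$$
\mathrm E\sup_\Phi|M(\phi)X|^2\le\mathrm E\sup_\Phi X'M(\phi^2)X\le n\sigma^2+28\,bR_n(\Phi).
$$

It remains to use $2\sqrt{xbR_n}\le R_n+bx$. $\square$

For Theorem 2.7 we need two lemmas. Let $R(\mu)$ be the Poisson version of (5), defined in the Appendix. Add to $S$ a point where every $\phi$ vanishes. Then Theorem 2.4 applies to any $\mu$-admissible measure, with $m=\max(1,\lceil\mu(S)\rceil)$ independent points whose law on $S$ is $\mu/m$. By Theorem 2.3 and Lemma A.1, for standard normal $X$,

$$
\mathrm E\|Q\|_\Phi\le CR(\mu). \tag{15}
$$

LEMMA 5.1. *Let $M$ be $nP$-admissible. Let $X,\tilde X$ be standard normal and $U_k,\tilde U_k$ uniform on $[0,1]$, all independent. Put $\Pi_p=\operatorname{diag}(\mathbf 1\{U_k\le p\})$, and define $\tilde\Pi_p$ likewise. For $p,\tilde p\in(0,1]$,*

$$
\mathrm E\|X'\Pi_pM(\phi)\tilde\Pi_{\tilde p}\tilde X\|_\Phi\le C\,R(pnP)^{1/2}R(\tilde pnP)^{1/2}.
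$$

PROOF. By symmetry, assume $p\le\tilde p$. Condition on $\Pi_{\tilde p}$ and $\tilde\Pi_{\tilde p}$, and let $\Pi$ be their entrywise maximum. We may replace $M$ by $\Pi M\Pi$, which is admissible for $\mu=\sum_k\Pi_{kk}M_{kk}$. Each $M_{kk}$ has mass at most one, and $\mathrm E\mu\le2\tilde pnP$.

Represent $\Pi M\Pi$ by (7), using fresh randomness, and put $\gamma_i=a_i'\Pi_pX$. By Jensen's inequality and (A1), the left-hand side in the lemma is at most $c_0\mathrm E\|\sum_i\gamma_i\eta_i\phi(Z_i)\|_\Phi$. For any $\tau>0$ we have $|\gamma_i\eta_i|\le\tau\eta_i^2+\gamma_i^2/\tau$. By (A2) we obtain the bound

$$
c_0\tau\,\mathrm E\Big\|\sum_ir_i\eta_i^2\phi(Z_i)\Big\|_\Phi+\frac{c_0}\tau\,\mathrm E\Big\|\sum_ir_i\gamma_i^2\phi(Z_i)\Big\|_\Phi. \tag{16}
$$

By (A2) and Lemma A.1, the first expectation is at most $C\,\mathrm ER(\mu)\le CR(\tilde pnP)$.

For the second, put $w_i=|\Pi_pa_i|^2\le1$ and $\nu=\sum_iw_i\delta_{Z_i}$. Fix everything except $X$. The matrices $\Pi_pa_ia_i'\Pi_p$ form a measure on the indices $i$ that is admissible for $\sum_iw_i\delta_i$. Apply (15) to the functions $i\mapsto r_i\phi(Z_i)$. The signs are absorbed by the symmetric multipliers, so

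$$
\mathrm E_X\Big\|\sum_ir_i(\gamma_i^2-w_i)\phi(Z_i)\Big\|_\Phi\le CR(\nu).
$$

Also $\mathrm E_r\|\sum_ir_iw_i\phi(Z_i)\|_\Phi\le CR(\nu)$, by Jensen's inequality and Lemma A.1(i).

Now write $\nu=\sum_k\mathbf 1\{U_k\le p\}\nu_k$, where $\nu_k=\sum_ia_{ik}^2\delta_{Z_i}$ has mass at most one. Given $\Pi_{\tilde p},\tilde\Pi_{\tilde p},Z,a$, the indicators are independent with means at most $p/\tilde p$. Apply Lemma A.1(ii) to these indicators, then to the $Z_i$, and then to $\Pi$:

$$
\mathrm ER(\nu)\le C\,\mathrm ER\Big(\frac p{\tilde p}\sum_i\delta_{Z_i}\Big)\le C\,\mathrm ER\Big(\frac p{\tilde p}\mu\Big)\le CR(pnP).
$$

Optimizing (16) over $\tau$ completes the proof. $\square$

LEMMA 5.2. *Let $M$ be $nP$-admissible. Let $(x_k,y_k)$ be independent centered pairs with $\|x_k\|_q,\|y_k\|_q\le1$, where $q>2$. If $k\mapsto s(k)$ and $k\mapsto t(k)$ are injective, then*

$$
\mathrm E\Big\|\sum_{k,l}(x_ky_l-\mathrm Ex_ky_l)M_{s(k)t(l)}(\phi)\Big\|_\Phi\le C_qR_{n,q}(\Phi).
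$$

*Entries with indices outside the range of $M$ are taken to be zero.*

PROOF. Put $\rho=\sum_{j\ge0}2^{j/q}R(2^{-j}nP)^{1/2}$.

*Terms with $k\ne l$.* Their sum is four times the average of $\sum_{k\in J,\,l\notin J}$ over a uniformly random index set $J$. For fixed $J$ we may replace $(y_l)$ by an independent copy, and then restore the missing terms by Jensen's inequality.

Next we symmetrize. By Markov's inequality, the tail of $|x_k|$ is at most that of $U^{-1/q}$ with $U$ uniform, and

$$
U^{-1/q}\le2\sum_{j\ge0}2^{j/q}\mathbf 1\{U\le2^{-j}\}.
$$

The same holds for $y_l$. Apply (A2) to each of the two sequences in turn, and replace signs by normal variables. The contribution is at most

$$
C\sum_{j,j'}2^{(j+j')/q}\,\mathrm E\|X'\Pi_{2^{-j}}M(\phi)\tilde\Pi_{2^{-j'}}\tilde X\|_\Phi\le C\rho^2,
$$

by Lemma 5.1.

*Terms with $k=l$.* Let $\mu_k=(M_{s(k)s(k)}+M_{t(k)t(k)})/2$. These measures have mass at most one, and their sum is at most $nP$. By positivity, $M_{s(k)t(k)}$ has a density bounded by one with respect to $\mu_k$. The tail of $|x_ky_k|$ is at most that of $U^{-2/q}$. With $\zeta_k$ as in Lemma A.1, symmetrization, Jensen's inequality and (A2) bound the contribution by

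$$
C\,\mathrm E\Big\|\sum_kr_kU_k^{-2/q}\phi(\zeta_k)\Big\|_\Phi\le C\sum_j2^{2j/q}R(2^{-j}nP)\le C\rho^2.
$$

*Comparison with* (8). If $m\le2^{-j}n<2m$ with $m\in\{1,2,4,\dots\}$, the $j$th term of $\rho$ is at most $C(n/m)^{1/q}R_m(\Phi)^{1/2}$. Since $R(tP)\le tR_1(\Phi)$ and $q>2$, the terms with $2^j>n$ sum to at most $C_qn^{1/q}R_1(\Phi)^{1/2}$. Hence $\rho^2\le C_qR_{n,q}(\Phi)$. $\square$

PROOF OF THEOREM 2.7. First set $Y_t=0$ for $|t|>t_0$ and restrict $A$ accordingly. Then $A'MA/K^2$ is a finite-dimensional $nP$-admissible measure.

Taking differences of successive conditional expectations, write $Y_t=\sum_{l\ge0}Y_t^{(l)}$. Here $Y_t^{(l)}$ is centered and depends only on the $\varepsilon_s$ with $|s-t|\le2^l$. Its $L_q$-norm is at most $e_l$, where $e_0=K$ and $e_l=2\psi(2^{l-1})$. By assumption, $\sum_l4^le_l\le C$.

Fix $l,l'$ and put $\ell=6\cdot2^{\max(l,l')}$. For $1\le a\le\ell$ and $a-\ell/2<b\le a+\ell/2$, the pairs

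$$
\big(Y^{(l)}_{a+k\ell},\,Y^{(l')}_{b+k\ell}\big),\qquad k\in\mathbf Z,
$$

depend on disjoint sets of innovations. So the centered bilinear form in $Y^{(l)}$ and $Y^{(l')}$ splits into $\ell^2\le36\cdot4^l4^{l'}$ sums of the type in Lemma 5.2. Summing over $l,l'$ gives the bound $C(\sum_l4^le_l)^2R_{n,q}(\Phi)$.

The same decomposition shows that $\mathrm E(\sum_tc_tY_t)^2\le C\sum_tc_t^2$. Hence the truncated vector $AY$ converges in $L_2$ as $t_0\to\infty$, and the bound passes to the limit. The last assertion of the theorem follows from

$$
\frac{R_{n,q}(\Phi)}{\sqrt n}=\Big(\sum_m\Big(\frac mn\Big)^{1/4-1/q}\Big(\frac{R_m(\Phi)}{\sqrt m}\Big)^{1/2}\Big)^2.\qquad\square \tag{17}
$$

For $q\ge4$, a sum as in Lemma 5.2 with scalar coefficients $B_{kl}$ has variance at most $2\sum B_{kl}^2$. The decomposition just used therefore also gives, for every matrix $B$,

$$
\operatorname{var}(X'BX)\le C\|B\|_F^2. \tag{18}
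$$

PROOF OF THEOREM 3.1. Put $\hat\phi=1/\hat f_n-1/f$. Comparing the likelihood at $\hat f_n$ and at $f$ gives

$$
c\|\hat\phi\|_2^2\le\int\Big\{\frac f{\hat f_n}-1-\log\frac f{\hat f_n}\Big\}dP\le-\int\hat\phi\,(I_n-f)\,dP\le\frac{|Q(\hat\phi)|}{2\pi n}+\|\hat\phi\|_2\|\mathrm EI_n-f\|_2.
$$

If $\|\hat\phi\|_2>\delta$, then $|Q(\hat\phi)|\le\|\hat\phi\|_2\,\|Q\|_{\mathcal F^*(f,\delta)}/\delta$. In all cases, therefore,

$$
\|\hat\phi\|_2\le\delta+C\Big\{\frac{\|Q\|_{\mathcal F^*(f,\delta)}}{n\delta}+\|\mathrm EI_n-f\|_2\Big\}.
$$

Use $|\hat f_n-f|\le K^2|\hat\phi|$, take expectations, and apply Theorem 2.7 or Theorem 2.3. $\square$

PROOF OF THEOREM 3.2. Let $Y=\Sigma^{-1/2}X$ and $\Gamma_\theta=I+M(\theta)$. The eigenvalues of $\Gamma_\theta$ lie in $[1/K,K]$. Minus twice the log-likelihood ratio is

$$
\Lambda(\theta)=\log\det\Gamma_\theta+Y'(\Gamma_\theta^{-1}-I)Y,
$$

and the estimator satisfies $\Lambda(\hat\theta)\le0$.

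Take a minimal $\delta$-net $(\theta_k)$ in $\Theta$. Write $\Gamma_k=\Gamma_{\theta_k}$ and $d_k=\|M(\theta_k)\|_F$. If $\gamma_i$ are the eigenvalues of $\Gamma_k$, then

$$
\mathrm Ee^{-\Lambda(\theta_k)/4}=\prod_i\Big(\frac{2\sqrt{\gamma_i}}{1+\gamma_i}\Big)^{1/2}\le e^{-cd_k^2}.
$$

Hence, with probability at least $1-e^{-x}$,

$$
\Lambda(\theta_k)\ge4cd_k^2-4(Kn\delta^2+x)\qquad\text{for all }k. \tag{19}
$$

Let $Q_k$ be the process (3) for $Y$ and the measure $\Gamma_k^{-1}M\Gamma_k^{-1}$. This measure is $nP$-admissible after division by $K^2$. Apply Corollary 2.5 at level $Kn\delta^2+x$. With probability at least $1-2e^{-x}$,

$$
\|Q_k\|_{\Theta_\delta}\le C(n\delta^2+x)\qquad\text{for all }k. \tag{20}
$$

Choose $k$ with $\|\hat\theta-\theta_k\|_2\le\delta$ and put $\Delta=M(\hat\theta-\theta_k)$. By (A3), $\|\Delta\|_F^2\le n\delta^2$. Convexity of the inverse and Taylor's formula give

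$$
\Gamma_{\hat\theta}^{-1}\succeq\Gamma_k^{-1}-\Gamma_k^{-1}\Delta\Gamma_k^{-1},\qquad\log\det\Gamma_{\hat\theta}\ge\log\det\Gamma_k+\operatorname{tr}(\Gamma_k^{-1}\Delta)-\tfrac12K^2\|\Delta\|_F^2.
$$

Consequently,

$$
0\ge\Lambda(\theta_k)-Q_k(\hat\theta-\theta_k)-\operatorname{tr}\{(\Gamma_k^{-2}-\Gamma_k^{-1})\Delta\}-\tfrac12K^2n\delta^2.
$$

The trace is at most $K^2d_k\sqrt n\,\delta$. So (19) and (20) imply $d_k^2\le C(n\delta^2+x)$. The divergence is at most $C\|M(\hat\theta)\|_F^2\le C(d_k^2+n\delta^2)$. $\square$

PROOF OF THEOREM 4.1. The class $\Phi$ is totally bounded in $L_2(P)$ and has an integrable envelope. The multiplier central limit theorem and its version in mean ([20], Theorem 2.9.2 and Lemma 2.3.11) give

$$
\lim_{\delta\to0}\limsup_{m\to\infty}R_m(\Phi_\delta)/\sqrt m=0.
$$

The weights $(m/n)^{1/4-1/q}$ in (17) have bounded sum and tend to zero for each fixed $m$. Theorem 2.7 now proves (i).

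For (ii), it remains to prove convergence of the finite-dimensional distributions. By (18) and (A3), $\operatorname{var}E_n(\phi)\le C\|\phi\|_2^2$. It therefore suffices to treat the functions $w(u)\cos k\lambda$ and $w(u)\sin k\lambda$, whose span is dense. The process vanishes on the latter. On the former it equals (10) with $w(t/n)$ replaced by

$$
b_t=\frac n{H_N}\sum_{j=1}^Lh_{t-j+1}h_{t-j+1+k}\int_{(j-1)/L}^{j/L}w(u)\,du,
$$

where $h_s=0$ outside $\{1,\dots,N\}$.

If $N\to\infty$ and $N/n\to0$, the $b_t$ are bounded, and $b_t-w(t/n)\to0$ uniformly for $N\le t\le L$. So $\sum_t(b_t-w(t/n))^2=o(n)$, and the difference from (10) is negligible by (18). For the ordinary periodogram and $w\equiv1$, we have $b_t=1$. $\square$

PROOF OF THEOREM 4.3. Here $M(\phi)$ is the Toeplitz matrix of the Fourier coefficients of $\phi$. Thus $M(\phi)=M(V_n\phi)$, and the upper bound follows from Theorem 2.3.

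For the lower bound, let $D(\Phi)=\mathrm E\|Y'M(\phi)\tilde Y\|_\Phi$ with independent standard normal $Y,\tilde Y$. The process $2X'M(\phi)\tilde X$ has the law of a difference of two copies of $Q$. By (A1), $D(\Phi)\le C\,\mathrm E\|Q\|_\Phi$.

Put $d=\lfloor n/10\rfloor$, $C_x=\operatorname{diag}(\cos tx)_t$ and $S_x=\operatorname{diag}(\sin tx)_t$. Then

$$
M(V_d\phi)=\frac1{2\pi}\int v_d(x)\{C_xM(\phi)C_x+S_xM(\phi)S_x\}\,dx.
$$

Since $\int|v_d|\le6\pi$, (A1) gives $D(V_d\Phi)\le6D(\Phi)$.

Let $m=6d$ and $\lambda_j=2\pi j/m$. Replace $Y$ by its restriction to $\{2d+1,\dots,8d\}$. Replace $\tilde Y$ by the periodic extension of $m$ independent normal variables to $\{1,\dots,10d\}$, with zeros elsewhere. The new covariances are at most $I$ and $2I$. Every $\psi\in V_d\Phi$ has degree less than $2d$, so the bilinear form becomes a symmetric circulant with eigenvalues $\psi(\lambda_j)$. These circulants have a common real eigenbasis. By (A1), and because $\xi_j$ is a sum of two copies of $\eta_j\tilde\eta_j$,

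$$
\mathrm E\Big\|\sum_{j=1}^m\xi_j\psi(\lambda_j)\Big\|_{V_d\Phi}\le2\sqrt2\,D(V_d\Phi). \tag{21}
$$

Quadrature on this grid is exact for degrees below $m$, so $\psi(\lambda)=m^{-1}\sum_j\psi(\lambda_j)v_{2d}(\lambda-\lambda_j)$. Let $\zeta_j$ be independent and uniform on $[\lambda_j,\lambda_{j+1})$. Since $|v_{2d}(x)|\le Cd/(1+d^2x^2)$ on $[-\pi,\pi]$,

$$
\sum_j\xi_j\psi(\zeta_j)=\sum_{-m/2<l\le m/2}\ \sum_j\xi_jw_{jl}\,\psi(\lambda_{j+l}),\qquad|w_{jl}|\le\frac C{1+l^2}.
$$

By (A2), the expected supremum of this process is at most a constant times the left-hand side of (21). By Lemma A.1 and $n\le4m$, it is at least $cR_n(V_d\Phi)$. This proves (11).

The finite-dimensional distributions converge to normal laws with variance $4\pi\int\phi^2f^2\,d\lambda$. This holds for bounded $\phi$ by [2], and extends to $L_2$ by (18) and (A3). So total boundedness and (12) are sufficient for weak convergence.

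Conversely, a tight Gaussian limit implies total boundedness and asymptotic equicontinuity in probability for its standard deviation metric ([20], Example 1.5.10). That metric is equivalent to $\|\cdot\|_2$. The first two moments of the norm of a Gaussian chaos are equivalent ([15], Section 3.2). By the Paley–Zygmund inequality, equicontinuity therefore also holds in mean. The lower bound in (11) with $n=10d$, together with $R_d\le R_{10d}$, gives (12). $\square$

PROOF OF PROPOSITION 4.4. For $v\in\{-1,1\}^n$, let $J_n^v$ be the pre-periodogram of $v$. Put $\phi_v(u,\lambda)=(2\pi/n)J_n^v(\lceil nu\rceil/n,\lambda)$. Parseval's identity gives $F_n^J(\phi_v)=(v'X)^2/n^2$, so

$$
\sqrt n\,(F_n^J-\mathrm EF_n^J)(\phi_v)=n^{-1/2}\{(v'X)^2/n-1\}. \tag{22}
$$

For fixed $t$, the coefficients at lags $1,2,3,\dots$ are proportional to $v_{t+1}v_t$, $v_{t+1}v_{t-1}$, $v_{t+2}v_{t-1},\dots$. Each involves a new coordinate, so they are independent signs when $v$ is uniform. Apply Hoeffding's inequality for all $t$ on a grid of $O(n)$ frequencies. It follows that at least half of all $v$ satisfy $\|\phi_v\|_\infty\le\epsilon_n:=C\sqrt{\log n/n}$.

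A Hamming ball of radius $n/4$ contains a fraction at most $e^{-n/8}$ of the cube. For large $n$ we can therefore select a set $\mathcal V_n$ of $\lceil\exp\sqrt{n\log n}\,\rceil$ such vectors at mutual distances at least $n/4$. By Sudakov's minoration and Gaussian concentration, $\max_{\mathcal V_n}(v'X)^2/n\ge c\sqrt{n\log n}$ with probability tending to one. The maximum of (22) is then at least $c'\sqrt{\log n}$.

Let $\Phi$ consist of $0$ and all $\phi_v$ with $v\in\mathcal V_n$, for large $n=2^l$. Its sup-norm covering number at radius $\epsilon$ is at most $1+\sum_{n:\epsilon_n>\epsilon}|\mathcal V_n|$. The logarithm of this is $O(\epsilon^{-1}\log(1/\epsilon))$. $\square$

## APPENDIX: AUXILIARY RESULTS

The following three facts are standard.

(A1) If $W,\tilde W$ are centered Gaussian vectors with $\operatorname{cov}W\preceq\operatorname{cov}\tilde W$, then $\mathrm E\Psi(W)\le\mathrm E\Psi(\tilde W)$ for convex $\Psi$.

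(A2) Let $(\alpha_k)$ and $(\beta_k)$ each be independent symmetric variables. Suppose that $\Pr(|\alpha_k|>t)\le\kappa\Pr(|\beta_k|>t)$ for all $t>0$, where $\kappa\ge1$. Then $\mathrm E\|\sum\alpha_kx_k\|\le\kappa\,\mathrm E\|\sum\beta_kx_k\|$ for fixed vectors $x_k$ in a normed space ([15], Lemma 4.6). This includes the contraction principle. Also, by Jensen's inequality, $\mathrm E\|\sum r_k\,\mathrm E|\beta_k|\,x_k\|\le\mathrm E\|\sum\beta_kx_k\|$.

(A3) If $M$ is $nP$-admissible, then $M(\phi)^2\preceq M(\phi^2)$ (Kadison's inequality). In particular, $\|M(\phi)\|_F^2\le n\|\phi\|_2^2$. Indeed, Cauchy–Schwarz gives $(x'M(\phi)y)^2\le x'M(S)x\cdot y'M(\phi^2)y$.

For a finite measure $\mu$, let $R(\mu)=\mathrm E\|\sum_i\xi_i\phi(z_i)\|_\Phi$, where $(z_i)$ is a Poisson process with intensity $\mu$. This quantity is increasing and subadditive in $\mu$. The next lemma is a form of Poissonization.

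LEMMA A.1. *Let $\mu_1,\dots,\mu_m$ be measures of mass at most one. Let $\zeta_k$ be independent with law $\mu_k$ on $S$, the remaining mass being placed at a point where every $\phi$ vanishes.*

(i) *We have*

$$
\tfrac16R\Big(\sum_k\mu_k\Big)\le\mathrm E\Big\|\sum_k\xi_k\phi(\zeta_k)\Big\|_\Phi\le2R\Big(\sum_k\mu_k\Big).
$$

*In particular, $R(mP)$ and $R_m(\Phi)$ are equivalent.*

(ii) *If the $\mu_k$ are random and independent, then $\mathrm ER(\sum_k\mu_k)\le12R(\sum_k\mathrm E\mu_k)$.*

PROOF. Put $p_k=\mu_k(S)$. The Poisson process is a union of independent clusters. The $k$th has a Poisson$(p_k)$ number $N_k$ of points with law $\mu_k/p_k$. Keeping only the first point of each cluster decreases the expected norm. Since $\Pr(N_k\ge1)\ge p_k/2$, (A2) gives the second inequality in (i).

For the first, let $L_k=\sum_{i\le N_k}|\xi_{ki}|$. Choose an index $I$ in the cluster with probabilities $|\xi_{ki}|/L_k$. The cluster sum is a conditional expectation of $L_k\operatorname{sign}(\xi_{kI})\phi(z_{kI})$. Given $L_k>0$, the sign and the point are independent of each other and of $L_k$. Moreover,

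$$
\Pr(L_k>t)\le e^{-t/2}\,\mathrm E[2^{N_k};N_k\ge1]\le3p_ke^{-t/2}=3p_k\Pr(2|\xi_k|>t).
$$

Jensen's inequality and (A2) complete the proof of (i).

For (ii), apply (i) conditionally on the $\mu_k$. Unconditionally, the $\zeta_k$ are independent with laws $\mathrm E\mu_k$, so (i) applies once more. $\square$
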